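\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
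\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notn}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Waldhausen's chromatic tower]{Waldhausen's chromatic tower for complex cobordism and the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Waldhausen's Chromatic Convergence Conjecture for $MU$ and $BP$: the maps $K(MU_{(p)})\to\holim K(L_nMU)$ and $K(BP)\to\holim K(L_nBP)$ are weak equivalences. We deduce that at every prime, the map $K(\bS_{(p)})\to\holim K(L_n\bS)$ has a retraction as a map of $E_\infty$ ring spectra. Neither statement requires localizing or completing $K$-theory.
\end{abstract}

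\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Fix a prime $p$. By a theorem of Hopkins--Ravenel, the $p$-local sphere is the homotopy limit of its localizations $L_n\bS$ with respect to the Johnson--Wilson theories $E(n)$. Waldhausen~\cite{Wal} proposed to approach the algebraic $K$-theory of the sphere through this tower of ring spectra, and predicted that nothing is lost in doing so.

\begin{conj}[Waldhausen's Chromatic Convergence Conjecture]\label{conj:W}
The map
\[
K(\bS_{(p)})\longrightarrow\holim_n K(L_n\bS)
\]
is a weak equivalence.
\end{conj}

Waldhausen's own formulation uses the finite localizations $L_n^f$, which were then expected to agree with the $L_n$. The two versions are related by the factorization
\begin{equation}\label{eq:factor}
K(\bS_{(p)})\longrightarrow\holim K(L_n^f\bS)\longrightarrow\holim K(L_n\bS).
\end{equation}

McClure--Staffeldt~\cite{MS} proved the variant of the conjecture in which $L_n\bS$ is replaced by its connective cover, and Blumberg--Mandell--Yuan~\cite{BMY1} proved the variant in which $K$ is replaced by $p$-complete $TC$. A computation of $K(L_n\bS^\wedge_p)[1/p]$ by Burklund--Levy is announced in~\cite{Levy}. The closest earlier result on the conjecture itself is the theorem of Blumberg--Mandell--Yuan~\cite{BMY2} that the first map in~\eqref{eq:factor} is split injective after localizing $K$-theory at $p$. Their proof depends on the purity theorem of Land--Mathew--Meier--Tamme~\cite{LMMT}, which concerns $L_n^f$ and not $L_n$, and they leave the splitting for $L_n$ as an open problem~\cite[\S7]{BMY2}. Our first theorem solves it, integrally and multiplicatively.

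\begin{thm}\label{main:sphere}
For every prime $p$, the map of commutative ring spectra
\[
K(\bS_{(p)})\longrightarrow\holim K(L_n\bS)
\]
has a retraction in commutative ring spectra. By~\eqref{eq:factor}, so does the map $K(\bS_{(p)})\to\holim K(L_n^f\bS)$.
\end{thm}

We obtain this by proving the full conjecture with complex cobordism in place of the sphere. To include ring spectra that are not $p$-local, write $L_n^p$ for localization with respect to $\bS[1/p]\vee K(1)\vee\dotsb\vee K(n)$, and $L_n^{p,f}$ for the analogous localization with the telescopes $T(i)$ in place of the $K(i)$. On $p$-local spectra these are $L_n$ and $L_n^f$. Choose polynomial generators of $\pi_*MU$ so that the generator $v_n$ of degree $2p^n-2$ is congruent mod $p$ to the coefficient of $x^{p^n}$ in the $p$-series, and put $v_0=p$.

\begin{defn}
An $MU$-algebra $R$ is \emph{polynomial} if $\pi_*R$ is a polynomial ring, over a regular Noetherian commutative ring concentrated in degree zero, on a set of homogeneous variables that includes $v_1,v_2,\dotsc$.
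\end{defn}

The basic examples are $MU$, $MU_{(p)}$, and $BP$ (an $MU$-algebra by~\cite{CM}).

\begin{thm}\label{main:MU}
Let $R$ be a polynomial $MU$-algebra. Then
\[
K(R)\longrightarrow\holim K(L_n^pR)
\]
is a weak equivalence, and for each $d\in\bZ$ the map from the constant tower $K_d(R)$ to the tower $\{K_d(L_n^pR)\}$ is a pro-isomorphism. In particular,
\[
K(MU_{(p)})\simeq\holim K(L_nMU)\qquad\text{and}\qquad K(BP)\simeq\holim K(L_nBP).
\]
\end{thm}

The chromatic and finite localizations agree on $MU$-modules (Proposition~\ref{prop:cech}), so this settles both versions of the conjecture for these ring spectra. The proof gives a rate of convergence, which we state in the following notation.

\begin{notn}
For a ring spectrum $R$ and $n\geq0$, let $\Phi_n(R)$ be the fiber of $K(R)\to K(L_n^pR)$.
\end{notn}

\begin{thm}\label{main:rate}
Let $R$ be a polynomial $MU$-algebra. For $n\geq 0$ and $N\geq n+2$, the map $\Phi_N(R)\to\Phi_n(R)$ factors through an $(N-2n-1)$-connective spectrum.
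\end{thm}

The passage from $MU$ to $\bS$ is by the descent theorem of Dundas--Rognes~\cite{DR}, and it applies to other ring spectra as well. Theorem~\ref{main:sphere} is the case $A=\bS_{(p)}$ of part~(ii) below.

\begin{thm}\label{main:split}
Let $A$ be a connective ring spectrum such that $MU\sma A$ is polynomial, and let $A^\bullet$ be the cosimplicial ring spectrum $A\sma MU^{\sma(\bullet+1)}$.
\begin{enumerate}
\item The map $K(A)\to\holim_n\Tot K(L_n^pA^\bullet)$ is a weak equivalence.
\item The map $K(A)\to\holim_n K(L_n^pA)$ has a retraction, natural in $A$. When $A$ is commutative, it is a retraction of commutative ring spectra.
\item Given $d\geq0$, the map of truncations $\tau_{[0,d]}K(A)\to\tau_{[0,d]}K(L_n^pA)$ has a retraction for all sufficiently large $n$.
\end{enumerate}
Parts \textup{(ii)} and \textup{(iii)} also hold with $L_n^{p,f}$ in place of $L_n^p$.
\end{thm}

The hypothesis holds for $\bS$, $\bS_{(p)}$, $\bS^\wedge_p$, $MSU$, and $MSp$. It also holds for $\Sigma^\infty_+\Omega X$ when $X$ is a sphere of positive dimension, a torus, or $SU(m)$, so the theorem applies to Waldhausen's algebraic $K$-theory of these spaces. The cases $A=\bS_{(p)}$ and $A=\bS$ contain the two splitting theorems of~\cite{BMY2}; see Remark~\ref{rem:variants}.

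We do not prove Conjecture~\ref{conj:W} itself. What remains of it is a question about descent, by the following immediate consequence of Theorem~\ref{main:split}(i).

\begin{cor}\label{main:defect}
Let $\Delta_n$ be the fiber of $K(L_n\bS)\to\Tot K(L_n(MU^{\sma(\bullet+1)}))$. Then
\[
\holim K(L_n\bS)\simeq K(\bS_{(p)})\vee\holim\Delta_n,
\]
and Conjecture~\ref{conj:W} holds if and only if $\holim\Delta_n$ is trivial.
\end{cor}

We now describe the proof of Theorem~\ref{main:rate} and the sources of its ingredients. The spectrum $\Phi_n(R)$ is the $K$-theory of the perfect $R$-modules supported on $v_0=\dotsb=v_n=0$. For an ordinary polynomial ring, forgetting the support condition on one variable induces the zero map on $K$-theory; this is the simplest case of Quillen's argument for Gersten's conjecture~\cite[\S7]{Qui}. That argument does not apply to $R$, which is polynomial only on homotopy groups. Nor should one expect a d\'evissage for $\Phi_n(R)$, in view of the counterexamples of Antieau--Barthel--Gepner~\cite{ABG} for $BP\langle n\rangle$. Instead we filter $\Phi_n(R)$ in such a way that Quillen's argument applies to each layer.

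The first step (Sections~\ref{sec:tools} and~\ref{sec:devissage}) presents $R$-modules as a localization of synthetic $R$-modules, in the sense of Hopkins--Lurie~\cite{HL} and Pstr\k{a}gowski~\cite{Pst}. The kernel of this localization does admit d\'evissage. This follows the pattern of Quillen's treatment of filtered rings by the Rees construction~\cite[\S6]{Qui} and of the localization sequences of Blumberg--Mandell~\cite{BM} and Barwick--Lawson~\cite{BL}. Synthetic modules are governed by connective ring spectra even after inverting the $v_i$, so trace methods apply to them. The second step (Section~\ref{sec:filtration}) uses a filtration on relative $TC$ that goes back to Brun~\cite{Brun} and Angeltveit~\cite{Ang} and is called the orbit filtration by Angelini-Knoll--Bay\i nd\i r~\cite{AKB}. The last step (Section~\ref{sec:rate}) shows that the maps in the chromatic tower raise this filtration.

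The strategy of reaching nonconnective ring spectra by d\'evissage followed by trace methods is the one used by Levy~\cite{Levy} for the $K(1)$-local sphere, where a related cancellation also appears. Formulas of Levy for certain $L_n$-local categories in terms of $TC$ are announced in~\cite{LS}; we have not seen that work.

\subsection*{Conventions}
We work in $\infty$-categories. Ring spectra and algebras are $E_1$, ``commutative'' means $E_\infty$, and modules are right modules. A spectrum is $m$-connective if its homotopy groups vanish below degree $m$, and $\map$ denotes the mapping spectrum. A $\bT$-spectrum is a spectrum with an action of the circle group. We write $K$ for nonconnective $K$-theory; Remark~\ref{rem:variants} treats connective $K$-theory.

For a compactly generated stable category $\cX$ and a localizing invariant $E$, we write $\cX^c$ for the compact objects and $E(\cX)$ for $E(\cX^c)$. We only use $E=K$ and $E=THH$, the latter with values in $\bT$-spectra~\cite{BGT}. Localizing invariants are additive on cofiber sequences of exact functors. We also use the Thomason--Neeman theorem~\cite[2.1]{Nee}: if a localizing subcategory $\cY\subset\cX$ is generated by a set of objects of $\cX^c$, then $\cY^c=\cY\cap\cX^c$ is the thick subcategory they generate, and $E(\cY)\to E(\cX)\to E(\cX/\cY)$ is a cofiber sequence.

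%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Descent and proof of Theorems~\ref{main:MU} and~\ref{main:split}}
\label{sec:descent}

In this section, we assume Theorem~\ref{main:rate} and deduce the other theorems of the introduction. We begin with an elementary observation that is used again in Section~\ref{sec:rate}.

\begin{prop}\label{prop:null}
Let $\{W_n\}\to\{X_n\}\to\{Y_n\}$ be a cofiber sequence of towers of spectra and let $l\geq m\geq n$. If $Y_l\to Y_m$ and $W_m\to W_n$ are null, then so is $X_l\to X_n$.
\end{prop}

\begin{proof}
The map $X_l\to X_m$ lifts to $W_m$, so $X_l\to X_n$ factors through $W_m\to W_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:MU}]
By Theorem~\ref{main:rate}, $\pi_d\Phi_N(R)\to\pi_d\Phi_n(R)$ is zero as soon as $N\geq\max(n+2,\,2n+d+2)$. Thus each tower $\{\pi_d\Phi_n(R)\}$ is pro-zero. The long exact sequence of homotopy groups gives the pro-isomorphisms, and the Milnor sequence shows that $\holim\Phi_n(R)$ is trivial.
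\end{proof}

We use the descent theorem in the following form. The connectivity statement is the cubical estimate by which it is proved in~\cite{DR}.

\begin{thm}[{Dundas--Rognes~\cite[1.1, 1.2]{DR}}]\label{thm:DR}
Let $A$ be a connective ring spectrum. The connectivity of the map from $K(A)$ to the partial totalization $\Tot_sK(A^\bullet)$ tends to infinity with $s$. In particular, $K(A)\simeq\Tot K(A^\bullet)$.
\end{thm}

Here it makes no difference whether $K$ is connective or not: the negative $K$-groups of a connective ring spectrum depend only on $\pi_0$~\cite[9.53]{BGT}, and $\pi_0A^\bullet$ is constant with value $\pi_0A$.

\begin{proof}[Proof of Theorem~\ref{main:split}]
Regard $A^j$ as an $MU$-algebra through the first factor of $MU$. Since $MU_*MU=MU_*[b_1,b_2,\dotsc]$, the ring $\pi_*A^j$ is a polynomial extension of $\pi_*(MU\sma A)$, so $A^j$ is polynomial. By Theorems~\ref{thm:DR} and~\ref{main:MU}, both maps in
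\[
K(A)\longrightarrow\Tot K(A^\bullet)\longrightarrow\Tot\holim_nK(L_n^pA^\bullet)\simeq\holim_n\Tot K(L_n^pA^\bullet)
\]
are weak equivalences. This proves (i).

By naturality, this composite also factors as
\[
K(A)\longrightarrow\holim_nK(L_n^pA)\longrightarrow\holim_n\Tot K(L_n^pA^\bullet),
\]
which gives the retraction in (ii). The functors $L_n^p$ and $K$ are lax symmetric monoidal (see~\cite{BGT2} for $K$), so for commutative $A$ all these maps are maps of commutative ring spectra.

For (iii), choose $s$ so that $K(A)\to\Tot_sK(A^\bullet)$ is an isomorphism on $\pi_i$ for $i\leq d$. Because $\Tot_s$ is built from finitely many cosimplicial degrees by a finite limit, Theorem~\ref{main:MU} implies that
\begin{equation}\label{eq:finite}
\tau_{[0,d]}K(A)\longrightarrow\tau_{[0,d]}\Tot_sK(L_n^pA^\bullet)
\end{equation}
is a pro-isomorphism on each homotopy group. Its fiber $W_n$ has homotopy groups only in degrees $-1$ through $d$, and these are pro-zero. Applying Proposition~\ref{prop:null} along the Postnikov tower, we see that $W_n\to W_0$ is null for $n$ large. The map $W_n\to\tau_{[0,d]}K(A)$ factors through $W_0$ and is then null as well, so~\eqref{eq:finite} has a retraction. Since~\eqref{eq:finite} factors through $\tau_{[0,d]}K(L_n^pA)$, this proves (iii).

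The statements for $L_n^{p,f}$ follow by composing with $L_n^{p,f}A\to L_n^pA$.
\end{proof}

\begin{rem}\label{rem:variants}
The proof uses only the pro-isomorphisms of Theorem~\ref{main:MU} and the connectivity estimate of Theorem~\ref{thm:DR}. Both persist if $K$ is replaced throughout by connective $K$-theory, or by the $p$-localization of either version. Theorems~\ref{main:sphere}, \ref{main:MU}, and~\ref{main:split} therefore hold for these functors too. The splitting theorems of~\cite{BMY2} are stated for $p$-localized connective $K$-theory.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tools for studying $K$-theory with supports}
\label{sec:tools}

We now start work on Theorem~\ref{main:rate}. The first part of this section reviews synthetic modules. The second part imposes support conditions and identifies $\Phi_n(R)$ as $K$-theory with supports. The material is standard, and we include proofs in order to have it in the exact form we need.

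For a small additive category $\cA$, let $D(\cA)$ be the category of additive functors from $\cA^{\mathrm{op}}$ to spectra, with its pointwise $t$-structure. It is compactly generated by the objects $\nu P$ for $P\in\cA$, where $(\nu P)(Q)$ is the connective spectrum of maps from $Q$ to $P$. Restriction along $\nu$ identifies colimit-preserving functors from $D(\cA)$ to a presentable stable category with additive functors from $\cA$~\cite[\S C.1.5]{SAG}.

\begin{notn}
For a ring spectrum $A$, let $\cM(A)$ be the category of $A$-modules and let $\cP(A)\subset\cM(A)$ be the full subcategory of finite wedges of the modules $\Sigma^iA$, $i\in\bZ$. Its homotopy category $h\cP(A)$ is the category of finitely generated free graded $\pi_*A$-modules. Put
\[
\cD(A)=D(\cP(A))\qquad\text{and}\qquad\cG(A)=D(h\cP(A)).
\]
\end{notn}

The heart of each of $\cD(A)$ and $\cG(A)$ is the category of graded $\pi_*A$-modules, and we call the homotopy objects for these $t$-structures \emph{homotopy modules}. The functor $q\colon\cP(A)\to h\cP(A)$ induces a functor $q_!\colon\cD(A)\to\cG(A)$ that preserves colimits and compact objects. Its right adjoint $q^*$ is restriction, which preserves colimits and homotopy modules. Precomposition with $\Sigma^{-1}$ defines a $t$-exact automorphism $\sigma$ of $\cD(A)$ and of $\cG(A)$. It satisfies $\sigma\nu P\simeq\nu\Sigma P$ and commutes with $q_!$ and $q^*$. We call the objects $\sigma^jX$ the \emph{twists} of $X$.

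The inclusion of $\cP(A)$ in $\cM(A)$ extends to a colimit-preserving functor $\rho\colon\cD(A)\to\cM(A)$. Its right adjoint is $Y(M)=\map(-,M)$, which also preserves colimits. We extend $\nu$ to all $A$-modules by $\nu M=\tau_{\geq0}Y(M)$.

\begin{prop}\label{prop:tau}
There are cofiber sequences of endofunctors
\[
\Sigma\sigma^{-1}\xrightarrow{\ \tau\ }\mathrm{id}\longrightarrow q^*q_!
\qquad\text{and}\qquad
\Sigma^2\sigma^{-1}\longrightarrow q_!q^*\longrightarrow\mathrm{id}
\]
of $\cD(A)$ and $\cG(A)$, respectively. The functor $q^*$ preserves compact objects.
\end{prop}

\begin{proof}
On $\nu P$, the unit of the adjunction is the truncation $\nu P\to\tau_{\leq0}\nu P$. Its fiber is $\tau_{\geq1}Y(P)\simeq\Sigma\nu(\Sigma^{-1}P)$, naturally in $P$. Extending by colimits gives the first sequence, which shows in particular that $q^*$ takes the generators of $\cG(A)$ to compact objects.

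Let $U$ be the fiber of the counit. By the triangle identity, $Uq_!$ is the cofiber of $q_!\to q_!q^*q_!$, so $Uq_!\simeq\Sigma^2\sigma^{-1}q_!$. The restrictions of $\Sigma^{-2}U$ and $\sigma^{-1}$ to $h\cP(A)$ therefore take values in the heart and become isomorphic after composing with $q$. The heart is an ordinary category, so they are already isomorphic on $h\cP(A)$. Hence $U\simeq\Sigma^2\sigma^{-1}$.
\end{proof}

\begin{prop}\label{prop:rho}
The functor $Y$ is fully faithful, $\rho$ inverts $\tau$, and there is a natural equivalence
\[
Y\rho X\simeq\colim\bigl(X\xrightarrow{\ \tau\ }\Sigma^{-1}\sigma X\xrightarrow{\ \tau\ }\Sigma^{-2}\sigma^2X\longrightarrow\dotsb\bigr).
\]
\end{prop}

\begin{proof}
For $P\in\cP(A)$ and $j\in\bZ$, the map $\tau_{\geq-j}Y(P)\to Y(P)$ is $\Sigma^{-j}$ of the unit $\nu(\Sigma^jP)\to Y(\Sigma^jP)$, so its adjoint $\rho\tau_{\geq-j}Y(P)\to P$ is an equivalence. Taking $j=-1$ and $j=0$ shows that $\rho$ inverts $\tau$. Taking the colimit over $j$ shows that the counit $\rho Y\to\mathrm{id}$ is an equivalence on $P$, and hence on all modules.

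Write $X[\tau^{-1}]$ for the displayed colimit. The unit gives a natural map $X[\tau^{-1}]\to Y\rho(X[\tau^{-1}])\simeq Y\rho X$. It is an equivalence for $X=\nu P$, because $(\nu P)[\tau^{-1}]=\colim\tau_{\geq-j}Y(P)=Y(P)$. Both sides preserve colimits.
\end{proof}

For the rest of the section, let $A$ be an algebra over a commutative ring spectrum $k$ with $\pi_*k=\pi_*MU$. (Besides $MU$ itself, we will take for $k$ the associated graded of its Whitehead filtration.) Let $\cX$ stand for any one of $\cM$, $\cD$, $\cG$. When $\cX=\cM$, we put $\sigma=\Sigma$, take the generators to be the objects of $\cP(A)$, and take the homotopy module of $M$ to be $\pi_*M$.

If $x$ is one of the $v_i$ and has degree $a$, the action of $k$ gives a natural transformation $x\colon\sigma^a\to\mathrm{id}$ on $\cX(A)$ that induces multiplication by $x$ on homotopy modules. We write $X/x$ for its cofiber on $X$. We say that $X$ is \emph{$x$-torsion} if every element of every homotopy module of $X$ is killed by a power of $x$.

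\begin{notn}
Let $\cX_n(A)\subset\cX(A)$ be the full subcategory of objects that are $v_i$-torsion for $0\leq i\leq n$, with $\cX_{-1}(A)=\cX(A)$. For $I\subset\{0,\dotsc,n\}$, let $A[v_I^{-1}]$ be the $k$-algebra obtained by inverting $v_i$ for $i\in I$.
\end{notn}

The functor $q^*$ preserves these subcategories, and by the first sequence of Proposition~\ref{prop:tau}, so does $q_!$.

\begin{prop}\label{prop:supports}
Let $\cX$ be $\cM$, $\cD$, or $\cG$.
\begin{enumerate}
\item Let $x_1,\dotsc,x_r$ be among the $v_i$. The category of objects of $\cX(A)$ that are $x_j$-torsion for all $j$ is the localizing subcategory generated by the twists of the compact objects $G/x_1/\dotsb/x_r$, where $G$ runs over the generators of $\cX(A)$.
\item For a localizing invariant $E$, the object $E(\cX_n(A))$ is the total fiber of the $(n+1)$-cube $I\mapsto E(\cX(A[v_I^{-1}]))$. This identification is compatible with change of $n$ and with $q_!$.
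\end{enumerate}
\end{prop}

\begin{proof}
For (i), long exact sequences show that the listed objects are torsion. If $X$ is $x$-torsion, the colimit of $X\to\sigma^{-a}X\to\sigma^{-2a}X\to\dotsb$ is zero, so $X$ lies in the localizing subcategory generated by the twists of $X/x$. Applying this to $x_1,\dotsc,x_r$ in turn, an object $X$ that is torsion for all of them lies in the localizing subcategory generated by the twists of $X/x_1/\dotsb/x_r$. The last object depends on $X$ in a colimit-preserving way, so it lies in the localizing subcategory generated by the $G/x_1/\dotsb/x_r$.

For (ii), consider the base change functor $f_!\colon\cX(A)\to\cX(A[v_n^{-1}])$. Its right adjoint $f^*$ is conservative, preserves colimits, and is restriction of scalars on homotopy modules. The unit $X\to f^*f_!X$ induces localization at $v_n$ on homotopy modules: this is clear for the generators, and follows for all $X$ because localization is exact and preserves sums. By the triangle identity the counit is an equivalence. Thus $f_!$ is a localization whose kernel consists of the $v_n$-torsion objects. Both $f_!$ and $f^*$ preserve $v_i$-torsion objects, so $\cX_{n-1}(A[v_n^{-1}])$ is the quotient of $\cX_{n-1}(A)$ by $\cX_n(A)$. By (i) and the Thomason--Neeman theorem, we get a cofiber sequence
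\[
E(\cX_n(A))\longrightarrow E(\cX_{n-1}(A))\longrightarrow E(\cX_{n-1}(A[v_n^{-1}])).
\]
The category $\cX_n(A)$ maps to zero at every vertex $I\neq\emptyset$ of the cube, which gives a natural map from $E(\cX_n(A))$ to the total fiber. The cofiber sequence shows by induction on $n$ that it is an equivalence.
\end{proof}

The link with the chromatic tower is the following form of Ravenel's localization theorem; compare~\cite[\S6]{GM}.

\begin{prop}\label{prop:cech}
For an $MU$-algebra $R$, we have $L_n^{p,f}R\simeq L_n^pR$, and there is an equivalence of towers $\Phi_n(R)\simeq K(\cM_n(R))$.
\end{prop}

\begin{proof}
For an $MU$-module $M$, let $\Gamma M$ be the total fiber of the cube $I\mapsto M[v_I^{-1}]$ and let $CM$ be the cofiber of $\Gamma M\to M$. Then $CM$ is a finite limit of modules over the ring spectra $MU[v_i^{-1}]$, $0\leq i\leq n$. An $L_n^p$-acyclic spectrum is $p$-local and $E(n)$-acyclic, hence acyclic for each of these ring spectra (\cite[2.1]{Rav}, \cite[\S1]{Hov}). So $CM$ is $L_n^p$-local.

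On the other hand, $(\Gamma M)[v_i^{-1}]$ is trivial for $0\leq i\leq n$. For $i=0$ this says that $\Gamma M$ is $\bS[1/p]$-acyclic. For $i>0$, by~\cite{HS} we can take $T(i)$ to be the telescope of a self map of a type $i$ complex $V$ that induces a power of $v_i$ on $MU_*V$. Then $T(i)\sma MU\simeq V\sma MU[v_i^{-1}]$ as $MU$-modules, so $T(i)\sma\Gamma M$ is trivial. Thus $\Gamma M$ is $L_n^{p,f}$-acyclic, and $L_n^{p,f}M\simeq CM\simeq L_n^pM$.

For an $R$-module $M$ we have $CM\simeq M\sma_RCR$. It follows that $\cM(R)\to\cM(L_n^pR)$ is a localization with kernel $\cM_n(R)$, and the Thomason--Neeman theorem applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A localization sequence for $\Phi_n(R)$}
\label{sec:devissage}

In this section, $R$ is a polynomial $MU$-algebra and $\Lambda=\pi_*R$. We express $\Phi_n(R)$ in terms of $\cD_n(R)$ and $\cG_n(R)$.

The only property of $\Lambda$ that we use here is regularity: for each $r\geq0$, every finitely presented graded module over the group ring $\Lambda[\bZ^r]$ has a finite resolution by finitely generated projective graded modules. This holds because such a module is extended from a subring involving only finitely many of the variables, which is regular Noetherian and over which $\Lambda[\bZ^r]$ is flat. In particular, $\Lambda[\bZ^r]$ is graded coherent.

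\begin{thm}\label{thm:devissage}
There is a cofiber sequence of towers
\[
K(\cG_n(R))\xrightarrow{\ q^*\ }K(\cD_n(R))\xrightarrow{\ \rho\ }\Phi_n(R).
\]
\end{thm}

\begin{proof}
Let $\cN_n$ be the kernel of $\rho$ on $\cD_n(R)$. The homotopy modules of $Y(M)$ are shifts of $\pi_*M$, so $M$ lies in $\cM_n(R)$ exactly when $Y(M)$ lies in $\cD_n(R)$. By Proposition~\ref{prop:rho}, $Y\rho$ preserves $\cD_n(R)$. Therefore $\rho$ restricts to a localization $\cD_n(R)\to\cM_n(R)$.

If $X\in\cN_n$, the colimit in Proposition~\ref{prop:rho} vanishes, so $X$ lies in the localizing subcategory generated by the twists of $X/\tau\simeq q^*q_!X$. As in the proof of Proposition~\ref{prop:supports}(i), it follows that $\cN_n$ is generated by the objects $q^*q_!G$ with $G\in\cD_n(R)^c$. These are compact, so we have a cofiber sequence of towers
\[
K(\cN_n)\longrightarrow K(\cD_n(R))\longrightarrow K(\cM_n(R))\simeq\Phi_n(R).
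\]
Note also that $\cN_n$ contains every bounded object of $\cD_n(R)$, since for such an object the terms of the colimit are concentrated in lower and lower degrees. In particular, $q^*$ takes $\cG_n(R)^c$ into $\cN_n^c$. It remains to show that this functor is an equivalence on $K$-theory.

Let $\cY\subset\cX$ denote either $\cG_n(R)\subset\cG(R)$ or $\cN_n\subset\cD(R)$. The homotopy modules of an object of $\Fun(B\bZ^r,\cX)$ are graded $\Lambda[\bZ^r]$-modules. Call the object \emph{finite} if they are all finitely presented and only finitely many are nonzero. We claim that $\Fun(B\bZ^r,\cY)^c$ consists precisely of the finite objects that are $v_i$-torsion for $0\leq i\leq n$.

The compact generators of $\cY$ found above lie in the thick subcategory generated by the finitely generated free $\Lambda$-modules, viewed as objects of the heart. The objects induced from them are therefore finite, and they are compact generators of $\Fun(B\bZ^r,\cY)$. By coherence the finite objects form a thick subcategory, which gives one inclusion. Conversely, finitely generated free $\Lambda[\bZ^r]$-modules are compact in $\Fun(B\bZ^r,\cX)$ by Proposition~\ref{prop:tau}. By regularity, every finite object is then compact, and a finite torsion object lies in $\Fun(B\bZ^r,\cY)$ because it is bounded. This proves the claim.

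The claim shows that the $t$-structure restricts to a bounded $t$-structure on $\Fun(B\bZ^r,\cY)^c$. For $r=0$, it also shows that the $t$-exact functor $q^*\colon\cG_n(R)^c\to\cN_n^c$ is an equivalence on hearts. By Barwick's theorem of the heart~\cite[6.1]{Bar}, a stable category with a bounded $t$-structure has the same connective $K$-theory as its heart, so $q^*$ is an isomorphism on $K_d$ for $d\geq0$.

Finally, $K_{-1}$ vanishes on any small stable category with a bounded $t$-structure by~\cite[1.1]{AGH}. By the fundamental theorem for Laurent extensions of stable categories~\cite{Sau}, $K_{-1-r}(\cY)$ is a direct summand of $K_{-1}(\Fun(B\bZ^r,\cY))$. Hence both categories have trivial negative $K$-groups.
\end{proof}

\begin{notn}
For $E=K$ or $THH$ and a ring spectrum $A$, let $E^{\rel}(A)$ be the fiber of $q_!\colon E(\cD(A))\to E(\cG(A))$. When $A$ is a $k$-algebra as in Section~\ref{sec:tools}, let $E^{\rel}_n(A)$ be the fiber of $q_!\colon E(\cD_n(A))\to E(\cG_n(A))$.
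\end{notn}

By Proposition~\ref{prop:supports}(ii), $E_n^{\rel}(A)$ is the total fiber of the cube $I\mapsto E^{\rel}(A[v_I^{-1}])$.

\begin{cor}\label{cor:sequence}
Let $\{C_n\}$ be the cofiber of the self map $q_!q^*$ of the tower $\{K(\cG_n(R))\}$. There is a cofiber sequence of towers
\[
K_n^{\rel}(R)\longrightarrow\Phi_n(R)\longrightarrow C_n.
\]
For each $n$, the self map $q_!q^*$ is homotopic to $1+\sigma^{-1}$.
\end{cor}

\begin{proof}
The sequence relates the cofibers of $q^*$, $q_!q^*$, and $q_!$, the first of which is $\Phi_n(R)$ by Theorem~\ref{thm:devissage}. The last statement is additivity applied to the second sequence of Proposition~\ref{prop:tau}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A filtration on the relative term}
\label{sec:filtration}

In this section, we filter $K^{\rel}(A)$ so that the layers depend only on the graded ring $\pi_*A$. The ring spectrum $A$ is arbitrary, and in the application it is not connective.

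Call a graded spectrum \emph{diagonal} if its piece of weight $w$ has homotopy only in degree $w$, for every $w$. The diagonal graded spectra form the heart of a $t$-structure compatible with the smash product, and $\pi_*$ identifies this heart with graded abelian groups. Diagonal graded ring spectra and their diagonal bimodules are thus the same as graded rings and their graded bimodules. We write $H$ for the inverse of $\pi_*$, and we use the same symbol for a graded spectrum and for the wedge of its pieces. The associated graded of the Whitehead filtration $\tau_{\geq\bullet}A$ is
\[
\gr A=H\pi_*A.
\]
If $A$ is an $MU$-algebra, then $\gr A$ is an algebra over the commutative ring spectrum $\gr MU$, and $\gr(A[v_I^{-1}])\simeq(\gr A)[v_I^{-1}]$ naturally in $I$.

\begin{thm}\label{thm:filtration}
There is a filtration
\[
K^{\rel}(A)=F^1(A)\longleftarrow F^2(A)\longleftarrow\dotsb,
\]
natural in the ring spectrum $A$, such that $F^w(A)$ is $(w+1)$-connective and $F^w(A)/F^{w+1}(A)$ is a natural retract of $\Sigma\,THH^{\rel}(\gr A)_{h\bT}$. Moreover, the map of $\bT$-spectra $THH^{\rel}(\gr A)\to THH(\cD(\gr A))$ has a natural retraction.
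\end{thm}

We reduce this to a statement about connective ring spectra $B$. Write $E(B,\pi_0B)$ for the fiber of $E(B)\to E(\pi_0B)$. The grading on $\gr B$ gives a natural decomposition of $\bT$-spectra
\begin{equation}\label{eq:weights}
THH(\gr B)\simeq\bigvee_{w\geq0}THH(\gr B)_w,
\end{equation}
in which the summands with $w\geq1$ make up $THH(\gr B,\pi_0B)$. The following lemma is an integral form of the orbit filtration of~\cite{AKB}; compare~\cite{Brun,Ang}.

\begin{lem}\label{lem:orbit}
For a connective ring spectrum $B$, the spectrum $K(B,\pi_0B)$ has a natural decreasing filtration indexed by $w\geq1$, whose $w$th term is $(w+1)$-connective and whose $w$th layer is $\Sigma(THH(\gr B)_w)_{h\bT}$.
\end{lem}

We first explain why the lemma implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:filtration}]
We replace the category $\cP(A)$ by a ring of infinite matrices. Let $V=\bigvee_{i\in\bZ}S^i$ and $V_m=\bigvee_{|i|\leq m}S^i$. The ring spectrum $\bS\times\End(V_m)$ acts on $V$, through its second factor on $V_m$ and through its first factor on the remaining spheres. The same rule defines ring maps $\bS\times\End(V_m)\to\bS\times\End(V_{m+1})$ over $\bS$. Let $M$ be their colimit, and put
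\[
A^\sharp=\tau_{\geq0}(A\sma M)\simeq\colim_m\bigl(\tau_{\geq0}A\times\tau_{\geq0}(A\sma\End(V_m))\bigr).
\]
The projection $A^\sharp\to\tau_{\geq0}A$ has a natural section, given by the unit of $M$.

Let $e_i\in\pi_0M$ be the idempotent corresponding to $S^i$. The projective modules $e_iA^\sharp$ have mapping spectra
\[
\map(e_iA^\sharp,e_jA^\sharp)\simeq\tau_{\geq0}\Sigma^{j-i}A.
\]
Smashing over $A^\sharp$ with the bimodule $A\sma V$ therefore identifies the additive category they span with $\cP(A)$, naturally in $A$, and the thick subcategory they generate is $\cD(A)^c$. At the $m$th stage of the colimit, the corresponding modules for $|i|\leq m$ generate the perfect modules over the second factor, and the quotient by them is the category of perfect $\tau_{\geq0}A$-modules. Passing to the colimit, we obtain a natural cofiber sequence
\[
E(\cD(A))\longrightarrow E(A^\sharp)\longrightarrow E(\tau_{\geq0}A).
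\]
It maps to the analogous sequence $E(\cG(A))\to E(\pi_0A^\sharp)\to E(\pi_0A)$, and so
\begin{equation}\label{eq:sharp}
E^{\rel}(A)\simeq\Fib\bigl(E(A^\sharp,\pi_0A^\sharp)\longrightarrow E(\tau_{\geq0}A,\pi_0A)\bigr).
\end{equation}

Take $E=K$, filter both terms on the right by Lemma~\ref{lem:orbit}, and define $F^w(A)$ to be the fiber of the map on $w$th terms. Because of the section, $F^w(A)$ is a retract of a $(w+1)$-connective spectrum. The $w$th layer is $\Sigma(T_w)_{h\bT}$, where
\[
T_w=\Fib\bigl(THH(\gr(A^\sharp))_w\longrightarrow THH(\gr\tau_{\geq0}A)_w\bigr).
\]

Now give $S^i$ weight $i$. This makes $M$ a graded ring spectrum whose piece of weight $j$ is a wedge of $j$-spheres. Then $(\gr A)\sma M$ is diagonal, and its homotopy ring is naturally that of $A\sma M$: both are obtained from $\pi_*A$ by the same graded matrix construction. Taking connective covers gives a natural equivalence $(\gr A)^\sharp\simeq\gr(A^\sharp)$ over $\tau_{\geq0}\gr A\simeq\gr\tau_{\geq0}A$. Applying the preceding discussion to $\gr A$ with $E=THH$ and using~\eqref{eq:weights}, we get compatible natural equivalences
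\[
THH(\cD(\gr A))\simeq\bigvee_{w\geq0}T_w\qquad\text{and}\qquad THH^{\rel}(\gr A)\simeq\bigvee_{w\geq1}T_w.
\]
These provide both retractions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:orbit}]
For a bounded below cyclotomic spectrum $Z$, we use the integral theory of~\cite{NS},
\[
TC(Z)=\Fib\Bigl(\mathrm{can}-\varphi\colon Z^{h\bT}\longrightarrow\prod_{\ell\text{ prime}}(Z^{tC_\ell})^{h\bT}\Bigr).
\]
By~\cite[II.4.2]{NS}, $(Z^{tC_\ell})^{h\bT}$ is the $\ell$-completion of $Z^{t\bT}$. The Dundas--Goodwillie--McCarthy theorem (\cite{DGM}; see~\cite{Ras} for this formulation) says that the cyclotomic trace $K(B,\pi_0B)\to TC(B,\pi_0B)$ is a weak equivalence.

Let $X^\bullet$ be $THH$ of the filtered ring spectrum $\tau_{\geq\bullet}B$, formed in filtered spectra. Then $X^0=THH(B)$, and the layer $X_w=X^w/X^{w+1}$ is $THH(\gr B)_w$. Each $X^w$ is $w$-connective, since this property of filtered spectra is preserved by smash products and colimits. By~\cite[\S3, App.~A]{AMMN}, for each prime $\ell$ the Frobenius of $THH(B)$ refines naturally to equivariant maps
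\[
\varphi_\ell\colon X^w\longrightarrow(X^{\ell w})^{tC_\ell},
\]
compatible as $w$ varies. Composing with $X^{\ell w}\to X^w$ makes $X^\bullet$ a tower of cyclotomic spectra, and comparison with the case of $\pi_0B$ identifies $X^1$ with $THH(B,\pi_0B)$. We filter $K(B,\pi_0B)\simeq TC(X^1)$ by the spectra $TC(X^w)$.

For $w\geq1$ we have $\ell w\geq w+1$, so the Frobenius of the tower factors through the shifted tower $(X^{\bullet+1})^{tC_\ell}$. It is therefore naturally null on the layers, and $TC(X_w)$ is the fiber of the canonical map from $X_w^{h\bT}$ to the profinite completion of $X_w^{t\bT}$. By the norm sequence, this fiber is $\Sigma(X_w)_{h\bT}$ provided that $X_w^{t\bT}$ is already profinitely complete, that is, provided that $\map(\bS_\bQ,X_w^{t\bT})$ is trivial.

To check this, let $Q=\map(\bS_\bQ,X_w)$. The functor $\map(\bS_\bQ,-)$ preserves limits and lowers connectivity by at most one. Since $B\bT$ has finite type, it also commutes with $\bT$-homotopy orbits of bounded below spectra. So we must show that $Q^{t\bT}$ is trivial. Let $Z=THH(\gr B,\pi_0B)$. Since $\map(\bS_\bQ,-)$ kills $\ell$-complete spectra, the Dundas--Goodwillie--McCarthy theorem for $\gr B$ gives
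\[
\map(\bS_\bQ,Z)^{h\bT}\simeq\map(\bS_\bQ,TC(Z))\simeq\map(\bS_\bQ,K(\gr B,\pi_0B)).
\]
The right side is bounded below by~\cite[9.53]{BGT}. By~\eqref{eq:weights}, $Q^{h\bT}$ is a retract of the left side, so it is bounded below. So is $Q_{h\bT}$, and therefore so is $Q^{t\bT}$. But $Q$ is rational, so $Q^{t\bT}$ is a module over $H\bQ^{t\bT}$ and is $2$-periodic. Hence it is trivial.

This identifies the layers and shows that the $w$th layer is $(w+1)$-connective. Because the connectivity of $X^w$ tends to infinity, the homotopy limits over $w$ of $X^w$ and of $(X^w)_{hC_\ell}$ are trivial, and hence so are those of $(X^w)^{tC_\ell}$ and $TC(X^w)$. Thus $TC(X^w)\simeq\holim_uTC(X^w/X^u)$. This is the limit of a tower of $(w+1)$-connective spectra that is eventually constant on each homotopy group, so it is $(w+1)$-connective.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{main:rate}}
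\label{sec:rate}

Let $R$ be a polynomial $MU$-algebra and $\Lambda=\pi_*R$. The last two sections break $\Phi_n(R)$ into layers that depend only on $\gr R=H\Lambda$; note that $\cG(R)=\cG(\gr R)$. Over $\gr R$ we can use the characteristic sequence of the endomorphism $v_{n+1}$, as in Quillen's argument.

\begin{lem}\label{lem:gersten}
Let $\cX$ be $\cD$ or $\cG$, let $n\geq0$, and let $a=2p^{n+1}-2$. Write
\[
\iota\colon\cX_{n+1}(\gr R)^c\longrightarrow\cX_n(\gr R)^c
\]
for the inclusion. There is an exact functor $g$ with the same source and target, an equivalence $g\sigma\simeq\sigma g$, and a cofiber sequence of functors $g\sigma^a\to g\to\iota$.
\end{lem}

We postpone the proof of the lemma and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{main:rate}]
Because $a$ is even, $1-\sigma^a$ is divisible by $1+\sigma^{-1}$ in $\bZ[\sigma^{\pm1}]$. By Lemma~\ref{lem:gersten} and additivity, for each localizing invariant $E$ there is a map $h$ such that
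\begin{equation}\label{eq:divisible}
E(\iota)\simeq h\circ(1+\sigma^{-1})\simeq(1+\sigma^{-1})\circ h.
\end{equation}

We first show that the maps $C_{n+2}\to C_n$ in the tower of Corollary~\ref{cor:sequence} are null. Write $G_n=K(\cG_n(R))$, so that we have a cofiber sequence of towers
\[
G_n\longrightarrow G_n\longrightarrow C_n\longrightarrow\Sigma G_n
\]
whose first map is homotopic to $1+\sigma^{-1}$ at each level. The composite $C_{n+2}\to C_{n+1}\to\Sigma G_{n+1}$ agrees with $C_{n+2}\to\Sigma G_{n+2}\to\Sigma G_{n+1}$, which is null by the first factorization in~\eqref{eq:divisible}. So $C_{n+2}\to C_{n+1}$ lifts to $G_{n+1}$. The composite $G_{n+1}\to C_{n+1}\to C_n$ agrees with $G_{n+1}\to G_n\to C_n$, which is null by the second factorization. Hence $C_{n+2}\to C_n$ is null.

Next we show that the maps of $\bT$-spectra
\begin{equation}\label{eq:THHnull}
THH^{\rel}_{n+1}(\gr R)\longrightarrow THH^{\rel}_n(\gr R)
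\end{equation}
are null. By additivity and the first sequence of Proposition~\ref{prop:tau}, the self map $1+\sigma^{-1}$ of $THH(\cD_{n+1}(\gr R))$ is homotopic to $q^*q_!$. It is therefore null on the fiber of $q_!$. By~\eqref{eq:divisible}, the composite
\[
THH^{\rel}_{n+1}(\gr R)\longrightarrow THH(\cD_{n+1}(\gr R))\longrightarrow THH(\cD_n(\gr R))
\]
is null. This composite is also~\eqref{eq:THHnull} followed by $THH_n^{\rel}(\gr R)\to THH(\cD_n(\gr R))$. The latter map has a retraction, obtained by taking total fibers of the natural retractions in Theorem~\ref{thm:filtration}. So~\eqref{eq:THHnull} is null.

Now let $F_n^w$ be the total fiber of the $(n+1)$-cube $I\mapsto F^w(R[v_I^{-1}])$ given by Theorem~\ref{thm:filtration}. Then $F_n^1=K_n^{\rel}(R)$, and $F_n^w$ is $(w-n)$-connective. Each tower $\{F_n^w/F_n^{w+1}\}_n$ is a retract of the tower $\{\Sigma\,THH_n^{\rel}(\gr R)_{h\bT}\}_n$, so by the previous paragraph its maps are null.

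Fix $w\geq1$, and let $Q_n$ be the cofiber of $F_n^w\to F_n^1\to\Phi_n(R)$. By Corollary~\ref{cor:sequence}, the tower $\{Q_n\}$ has a finite filtration whose layers are $\{C_n\}$ and the $w-1$ towers $\{F_n^j/F_n^{j+1}\}$ for $1\leq j<w$. Applying Proposition~\ref{prop:null} repeatedly, any composite of $2+(w-1)$ consecutive maps in $\{Q_n\}$ is null. It follows that $\Phi_{n+w+1}(R)\to\Phi_n(R)$ lifts to $F_n^w$. Given $N\geq n+2$, take $w=N-n-1$. Then $\Phi_N(R)\to\Phi_n(R)$ factors through $F_n^{N-n-1}$, which is $(N-2n-1)$-connective.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gersten}]
Put $x=v_{n+1}$. Since $R$ is polynomial, $\Lambda=\Lambda'[x]$ for a graded subring $\Lambda'$ that contains $v_0,\dotsc,v_n$. Let $W$ be the graded $\Lambda$-bimodule $\Lambda\otimes_{\Lambda'}\Lambda$. As a right module it is free on the elements $x^j\otimes1$ for $j\geq0$, and we have a short exact sequence of bimodules
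\begin{equation}\label{eq:characteristic}
0\longrightarrow\Sigma^aW\xrightarrow{\ x\otimes1-1\otimes x\ }W\longrightarrow\Lambda\longrightarrow0,
\end{equation}
where $\Sigma^a$ denotes the shift of grading. Applying $H$ gives a cofiber sequence $\Sigma^aHW\to HW\to H\Lambda$ of $H\Lambda$-bimodules.

Define $g$ to be the colimit-preserving endofunctor of $\cX(H\Lambda)$ given on generators by
\[
g(\nu P)=
\begin{cases}
\nu(P\sma_{H\Lambda}HW)&\text{if }\cX=\cD,\\
\pi_*P\otimes_\Lambda W\quad\text{(an object of the heart)}&\text{if }\cX=\cG.
\end{cases}
\]
These formulas commute with suspension of $P$, so $g\sigma\simeq\sigma g$. The sequence~\eqref{eq:characteristic} gives a cofiber sequence $g\sigma^a(\nu P)\to g(\nu P)\to\nu P$, natural in $P$. (For $\cX=\cD$, we use here that $\nu$ preserves those cofiber sequences of modules that are short exact on homotopy groups.) Extending by colimits, we obtain a cofiber sequence $g\sigma^a\to g\to\mathrm{id}$ of endofunctors of $\cX(H\Lambda)$. It remains to check that $g$ takes $\cX_{n+1}(H\Lambda)^c$ into $\cX_n(H\Lambda)^c$.

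The object $g((\nu P)/x)$ is the cofiber of the map induced by left multiplication by $x$ on $W$. This is a split injection of right modules with cokernel $\Lambda$, so $g((\nu P)/x)\simeq\nu P$ is compact. By Proposition~\ref{prop:supports}(i), every compact $x$-torsion object lies in the thick subcategory generated by the twists of the objects $(\nu P)/x$. Hence $g$ takes compact $x$-torsion objects to compact objects.

For $i\leq n$, the element $v_i$ lies in $\Lambda'$, so left and right multiplication by $v_i$ agree on $W$. The homotopy modules of $g((\nu P)/v_i)$ are then killed by $v_i^2$. By Proposition~\ref{prop:supports}(i) again, $g$ preserves $v_i$-torsion objects. Together with the previous paragraph, this completes the proof.
\end{proof}

We end by noting why the argument stops short of Conjecture~\ref{conj:W}. Theorem~\ref{thm:filtration} applies to every ring spectrum, including $L_n\bS$. However, Theorem~\ref{thm:devissage} requires a regular homotopy ring, and Lemma~\ref{lem:gersten} requires the $v_n$ to be polynomial generators of it. Neither is available for the sphere, and we do not know whether the complementary summand $\holim\Delta_n$ of Corollary~\ref{main:defect} is trivial.

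%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
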